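\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathbb V}
\newcommand{\M}{\mathcal M}
\newcommand{\Pos}{\mathcal R^+}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}

\title{The Gromoll filtration, instantons\\ and diffeomorphisms of the 4-disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Hatcher's theorem, no exotic sphere arises from a family of diffeomorphisms of the $3$-disc. We study the next stage of the Gromoll filtration, the image $\Gamma^n_{n-4}$ of $\pi_{n-5}\Diff(D^4,\partial)$ in the group of homotopy $n$-spheres. We prove that for every $n\ge7$
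\[ \Gamma^n_{n-4}\longrightarrow \coker(J_n)_{(2)} \]
is the zero map. Thus the $4$-disc misses the entire $2$-primary cokernel of $J$. For example, no exotic sphere of dimension $8$, $14$, $16$ or $18$ arises from it.

The proof uses the moduli space of charge one instantons on a family of $4$-spheres. The main new fact is that its tangent bundle is $2$-locally fibre homotopy trivial. For families with fibrewise positive scalar curvature, the conclusion holds at all primes.
\end{abstract}

\section{Introduction}

Let $n\ge7$. Following Smale and Cerf \cite{Ce}, we identify the group $\Theta_n$ of homotopy $n$-spheres with $\Gamma^n=\pi_0\Diff(D^{n-1},\partial)$. An $i$-parameter family of diffeomorphisms of $D^{n-1-i}$ can be read as one diffeomorphism of $D^{n-1}$. This gives a homomorphism
\[ \lambda\colon\pi_i\Diff(D^{n-1-i},\partial)\to\Gamma^n, \]
whose image is written $\Gamma^n_{i+1}$. These subgroups form the Gromoll filtration \cite{G}
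\[ 0=\Gamma^n_{n-3}\subset\Gamma^n_{n-4}\subset\dots\subset\Gamma^n_2=\Gamma^n . \]
We compare it with the Kervaire--Milnor sequence \cite{KM}
\[ 0\to bP_{n+1}\to\Theta_n\xrightarrow{\ \Phi\ }\coker(J_n), \]
in which $bP_{n+1}$ consists of the spheres that bound parallelizable manifolds.

Exotic spheres can lie very deep in the filtration. After early examples of Antonelli, Burghelea and Kahn \cite{ABK}, Crowley and Schick \cite{CS} obtained spheres with non-zero $\alpha$-invariant from the $7$-disc in all dimensions $8j+2$. Crowley, Schick and Steimle \cite{CSS} then obtained such spheres from the $6$-disc in all dimensions $8j+1$ and $8j+2$, $j\ge1$.

In the other direction, Weiss \cite{We} bounded the depth of certain $bP$-spheres, and $\Gamma^n_{n-3}=0$ because $\Diff(D^3,\partial)$ is contractible \cite{Ha}. The latter argument is not available for $\Gamma^n_{n-4}$, since $\Diff(D^4,\partial)$ has infinite homotopy groups \cite{Wa}; see also \cite{KPT} and the survey \cite{Ko}. Our main result concerns this stage.

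\begin{theorem}\label{thm:main}
Let $n\ge7$ and $\Sigma\in\Gamma^n_{n-4}$. Then $\Phi(\Sigma)\in\coker(J_n)$ has odd order. Equivalently, an odd multiple of $\Sigma$ bounds a parallelizable manifold. In particular, $\Gamma^n_{n-4}$ has odd order for every even $n$.
\end{theorem}

Some consequences in low dimensions are listed in the Appendix. By \cite{CSS}, the statement becomes false if the $4$-disc is replaced by the $6$-disc. We do not decide whether $\Gamma^n_{n-4}=0$: the theorem leaves aside $bP_{n+1}$ and the odd-primary part of $\coker(J_n)$.

Let $G_4$ be the monoid of homotopy self-equivalences of $S^3$. For $\varphi\in\pi_{n-5}\Diff(D^4,\partial)$, the normal invariant of $\Sigma_\varphi:=\lambda(\varphi)$ has a natural lift $u(\varphi)\in\pi_n(G_4/O_4)$, recalled in Section~\ref{sub:normal}. The existence of this lift does not explain Theorem~\ref{thm:main}. For instance, the class $\varepsilon$ of the exotic $8$-sphere lives on $S^3$ \cite{To}, and so comes from $\pi_8(G_4)$. What we prove is the following stronger statement.

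\begin{theorem}\label{thm:stable}
For $n\ge7$ and every $\varphi\in\pi_{n-5}\Diff(D^4,\partial)$, the image of $u(\varphi)$ in the stable homotopy group $\pi^s_n(G_4/O_4)$ has odd order.
\end{theorem}

The proof is a parametrised form of Donaldson's cobordism argument \cite{Do}. The class $\varphi$ defines a bundle $E$ of $4$-spheres over $S^{n-4}$. The instantons of charge one on its fibres give a compact manifold $\M$ whose boundary maps to $E$ with degree one. We show that $u(\varphi)$ extends over $\M$, and that the tangent bundle of $\M$ is trivial as a $2$-local spherical fibration.

The second point was suggested by two known facts. The space of based connections on $S^4$ has the homotopy type of $\Omega^3S^3$ \cite{AJ}, and the canonical bundles over the configuration spaces of $\R^3$ have $2$-primary order dividing $4$ \cite{CCKN}. Instantons in families were applied to diffeomorphisms by Ruberman \cite{Ru}. Constraints on families of $4$-manifolds from Seiberg--Witten theory were obtained by Baraglia \cite{Ba}, and vanishing results for the Bauer--Furuta invariants of diffeomorphisms of $S^4$ by Lin and Mukherjee \cite{LM}.

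\subsection{Positive scalar curvature}

Let $\Pos(S^4)$ be the space of metrics of positive scalar curvature on $S^4$, based at the round metric $g_0$. Extending diffeomorphisms by the identity and pulling back $g_0$ gives the orbit map
\[ T\colon\Diff(D^4,\partial)\to\Pos(S^4). \]
In higher dimensions, Hitchin \cite{Hi} and Crowley--Schick \cite{CS} showed that $T_*\varphi\neq0$ whenever $\alpha(\Sigma_\varphi)\ne0$. In dimension four, the whole normal invariant can take the place of $\alpha$.

\begin{theorem}\label{thm:psc}
Let $n\ge7$ and $\varphi\in\pi_{n-5}\Diff(D^4,\partial)$. If $T_*\varphi=0$ in $\pi_{n-5}\Pos(S^4)$, then $\Sigma_\varphi$ bounds a parallelizable manifold.
\end{theorem}

So any odd-primary class in $\coker(J_n)$ coming from the $4$-disc would produce a non-trivial homotopy class of metrics on $S^4$.

\section{The normal invariant of a family of 4-discs}

Section~\ref{sub:normal} defines $u(\varphi)$, and Section~\ref{sub:bundles} expresses it through $SU(2)$-bundles. Section~\ref{sub:adams} contains the $K$-theory calculation in which the prime $2$ is singled out. Section~\ref{sub:moduli} constructs the moduli space, and the last two subsections prove the theorems. Throughout, $k=n-4\ge3$ and $\varphi\in\pi_{k-1}\Diff(D^4,\partial)$ is fixed.

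\subsection{The groups $\pi_{k-1}\Diff(D^4,\partial)$ and $\pi_n(G_4/O_4)$}\label{sub:normal}

The space $G_4/O_4$ is simply connected. Maps $Y\to G_4/O_4$ classify pairs $(W,f)$, where $W$ is a Euclidean vector bundle of rank $4$ over $Y$ and $f\colon Y\times S^3\to S(W)$ is a fibre homotopy equivalence.

Write $S^4=\R^4\cup\{\infty\}\supset D^4$, and write $B=S^k$ as a union $D^k\cup U$ of two hemispheres. Gluing $S^4\times D^k$ to $S^4\times U$ by $\varphi$ gives a smooth bundle $E\to B$. We denote its fibres by $E_b$ and its vertical tangent bundle by $T^v$.

Let $\Delta\subset E$ be the image of $D^4\times D^k$. Outside $\Delta$ and near $\partial\Delta$, the bundle $E$ comes with an identification with $S^4\times B$. Closing off $\Delta$ with a standard disc along this identification gives $\pm\Sigma_\varphi$. By the Alexander trick, the identification extends to a fibrewise homeomorphism
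\[ h\colon E\to S^4\times B . \]
We write $h_b\colon E_b\to S^4$ for its restriction to a fibre, and $q\colon E\to\Delta/\partial\Delta=S^n$ for the collapse map.

For $z\in\Delta\cap E_b$, identify $S(T^v_z)$ with a small geodesic sphere about $z$ in $E_b$. Then
\[ g_z\colon S(T^v_z)\to S^3,\qquad g_z(x)=\frac{h_b(x)-h_b(z)}{|h_b(x)-h_b(z)|}, \]
is a homotopy equivalence. With the flat metric near $\partial\Delta$, it is the standard identification there. The bundle $T^v|_\Delta$ and a fibre homotopy inverse of $g$ define the class
\[ u=u(\varphi)\colon\Delta/\partial\Delta\to G_4/O_4 . \]

\begin{lemma}\label{lem:normal}
Under the injection $\coker(J_n)\to\pi_n(G/O)$, the class $\Phi(\Sigma_\varphi)$ maps to the image of $\pm u$.
\end{lemma}

\begin{proof}
The image of $\Phi(\Sigma_\varphi)$ is the image of the smoothing invariant of $\Sigma_\varphi$ under $\pi_n(PL/O)\cong\pi_n(Top/O)\to\pi_n(G/O)$; see \cite[Section 2.2]{CS}. Up to sign, it is represented by $T\Delta$ together with the fibre homotopy trivialisation obtained by restricting $h$ to small spheres, relative to $\partial\Delta$.

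Choose a splitting $T\Delta=T^v\oplus\R^k$. Since $h$ covers the identity of $D^k$, near $z$ it has the form $(\xi,\eta)\mapsto(H(\xi,\eta),\eta)$, where $H(\xi,0)\ne0$ for $\xi\ne0$. The maps $(H(\xi,t\eta),\eta)$, $0\le t\le1$, vanish only at the origin. They deform the trivialisation to the join of $g_z$ with the identity of $S^{k-1}$.
\end{proof}

\subsection{Bundles of charge one}\label{sub:bundles}

Let $Y$ be a finite complex with a map to $B$, and let $E_Y\to Y$ be the pull-back of $E$. We use $h$ to identify $E_Y$ with $Y\times S^4$. A \emph{bundle of charge one} is a quaternionic line bundle $\V$ over $E_Y$, that is, an $SU(2)$-bundle, with $c_2=1$ on each fibre. We write $V=\V_\infty$ and $\V_0$ for its restrictions to $Y\times\{\infty\}$ and $Y\times\{0\}$.

Identify $\V$ with the pull-back of $\V_0$ over $Y\times\R^4$, and with the pull-back of $\V_\infty$ over $Y\times(S^4\smallsetminus\{0\})$. These identifications are unique up to homotopy. The transition function is a map
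\[ f\colon Y\times S^3\to S(W),\qquad W=\Hom_\HH(\V_0,\V_\infty), \]
of degree $\pm1$ on each fibre. So $(W,f)$ defines a homotopy class
\[ \nu(\V)\colon Y\to G_4/O_4 . \]
Let $\ad$ denote the associated adjoint bundle of rank $3$. Since $\V_0\cong\V_\infty$, we have $W\cong\R\oplus\ad V$. Therefore
\begin{equation}\label{eq:ad}
\ad V\text{ is stably fibre homotopy trivial.}
\end{equation}

\begin{lemma}\label{lem:lift}
Let $P$ be an $SO(3)$-bundle over $E_Y$ which on each fibre is the adjoint bundle of a bundle of charge one. Then $P\cong\ad\V$ for a bundle $\V$ of charge one, and $\nu(\V)$ depends only on $P$.
\end{lemma}

\begin{proof}
Lifts of $P$ exist locally over $Y$, and the isomorphisms between them are determined up to sign. The sign acts trivially on $W$ and $f$. Hence $P$ alone determines a pair $(W,f)$ with $W\cong\R\oplus P|_{Y\times\{\infty\}}$. As $S(W)$ is fibre homotopy trivial, $w_2(P)$ vanishes on $Y\times\{\infty\}$. It therefore vanishes on $Y\times S^4$, and a global lift exists.
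\end{proof}

Suppose that $Y\to B$ lifts to a map $c\colon Y\to E$. Let $V',V''$ be quaternionic line bundles over $Y$, and let
\[ \ell\colon c^*T^v\to\Hom_\HH(V',V'') \]
be a linear isometry. In the fibre over $y\in Y$, take the product bundle with fibre $V'_y$ over a small ball about $c(y)$, and the product bundle with fibre $V''_y$ over its complement. Glue them along the boundary sphere $S(T^v_{c(y)})$ by $\ell$. We say that a bundle of charge one is \emph{concentrated along $c$} if it is isomorphic to a bundle of this form. The radius of the ball plays no role.

\begin{lemma}\label{lem:conc}
If $\V$ is concentrated along $c$, then $\nu(\V)\simeq u\circ q\circ c$.
\end{lemma}

\begin{proof}
The data $(V',V'',\ell)$ amount to a spin structure on $c^*T^v$, with $V'$ and $V''$ as half-spinor bundles. Their order is fixed by the condition $c_2=1$. Changing the spin structure tensors $\V$ with a real line bundle and does not change $\ad\V$. The space $E$ is $2$-connected, so $T^v$ has a spin structure. By Lemma~\ref{lem:lift} it is thus enough to treat $Y=E$ and $c=\mathrm{id}$. Call the resulting map $\tau\colon E\to G_4/O_4$.

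Let $\tau_0\colon S^4\to G_4/O_4$ be the corresponding map for a single round sphere. Let $\mathbb S$ be the half-spinor bundle of $S^4$ with $c_2=1$. For $x\in S^4$, trivialise $\mathbb S$ by radial parallel transport on the hemispheres centred at $x$ and $-x$. The transition function is equivariant for the stabiliser $\mathrm{Spin}(4)$ of $x$, so it is $\pm$ Clifford multiplication. Hence the constant family $\mathbb S$, parametrised by $x\in S^4$, is concentrated along the identity. It follows that $\tau_0$ is null-homotopic, and so is
\[ \tau'=\tau_0\circ\mathrm{pr}_{S^4}\circ h\colon E\to G_4/O_4 . \]

Outside $\Delta$ the maps $\tau$ and $\tau'$ agree, because the small balls lie in the region where $E$ is a product. Now let $z\in\Delta\cap E_b$. The trivialisation over the small ball extends over $\R^4$, and the trivialisation over its complement extends over $S^4\smallsetminus\{h_b(z)\}$. The extensions are unique up to contractible choice. They identify $W$ with $T^v_z$. The transition function becomes a map
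\[ \R^4\smallsetminus\{h_b(z)\}\to S(T^v_z) \]
whose composite with the restriction of $h_b$ to the small sphere is the identity. After translating $h_b(z)$ to $0$, we see that $f$ is a homotopy inverse of $g_z$.

The same description makes $\tau'$ constant on $\Delta$, and the two descriptions agree on $\partial\Delta$. So $\tau$ is obtained from $\tau'$ by adding $u$ on the top cell. Since $\tau'$ is null-homotopic, $\tau\simeq u\circ q$.
\end{proof}

\subsection{Adams operations}\label{sub:adams}

Let $s\in\widetilde{KSp}(S^4)\cong\Z$ be a generator. Then $KSp(Y\times S^4)=KSp(Y)\oplus KO(Y)\cdot s$. So a bundle of charge one can be written as
\begin{equation}\label{eq:v}
\V=V+v\,s,\qquad v\in KO(Y).
\end{equation}
We choose the sign of $s$ so that $v$ has rank $1$. Let $V_\R$ be the real bundle of rank $4$ underlying $V$. Let $J(Y)$ be the group of stable fibre homotopy classes of vector bundles over $Y$.

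\begin{proposition}\label{prop:J}
For every bundle of charge one, $2v\,V_\R$ has odd order in $J(Y)$.
\end{proposition}

\begin{proof}
We may assume that $Y$ is connected. We work in complex $K$-theory and keep the names $\V,V,v,s$ for the corresponding complex classes. Then $s$ generates $\widetilde K(S^4)$, and $2vV_\R$ is the realification of $2vV$. Put $K=K(Y)\otimes\Z_{(2)}$.

The Adams conjecture, proved by Quillen \cite{Qu}, says that for each $\xi\in K(Y)$ the class $\psi^3\xi-\xi$ has $3$-power order in $J(Y)$. It is therefore enough to prove
\begin{equation}\label{eq:goal}
2vV-4\in(\psi^3-1)K .
\end{equation}

\emph{Step 1: relations.} We use the $\lambda$-ring identities
\begin{align*}
\lambda^2(\xi+\eta)&=\lambda^2\xi+\xi\eta+\lambda^2\eta,\\
\lambda^2(\xi\eta)&=\xi^2\lambda^2\eta+\eta^2\lambda^2\xi-2\lambda^2\xi\,\lambda^2\eta,
\end{align*}
together with $\psi^2\xi=\xi^2-2\lambda^2\xi$. We have $s^2=0$, $\lambda^2s=-2s$ and $\psi^3s=9s$. As $\V$ is an $SU(2)$-bundle, $\lambda^2\V=1$ and $\psi^3\V=\V^3-3\V$. The coefficients of $s$ in these two equations give, in $K$,
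\begin{equation}\label{eq:rel}
vV=2\psi^2v,\qquad 3\psi^3v=v(V^2-1).
\end{equation}

The element $v$ is a unit. Put $x=\psi^2(v)/v$ and $t=x-1$, so that $V=2x$ and $t$ is nilpotent. From $\psi^2V=V^2-2$ we obtain $\psi^2(V^2-1)=(V^2-1)(V^2-3)$. Since $V^2-1$ is a unit in $K$, the second relation in \eqref{eq:rel} gives
\[ \psi^3x=\frac{\psi^2\psi^3v}{\psi^3v}=x\,\frac{\psi^2(V^2-1)}{V^2-1}=4x^3-3x . \]
Equivalently,
\begin{equation}\label{eq:psi3}
\psi^3t=9t+12t^2+4t^3\qquad\text{in }K.
\end{equation}

Let $\bar K$ be the quotient of $K$ by the ideal of elements killed by $2$. The Adams operations descend to $\bar K$. The equation $\psi^2V=V^2-2$ reads $2\psi^2x=4x^2-2$, so
\begin{equation}\label{eq:psi2}
\psi^2t=4t+2t^2\qquad\text{in }\bar K.
\end{equation}
Put $d=-\lambda^2t-2t\in K$. This element is nilpotent, and \eqref{eq:psi2} gives $t^2=2d$ in $\bar K$.

\emph{Step 2: a model.} In the power series ring $\Q[[t]]$, write $1+t=\cosh\theta$, and let $\psi^m$ be the substitution $\theta\mapsto m\theta$. Then \eqref{eq:psi3} and \eqref{eq:psi2} hold in this ring. With $\lambda^2\xi=(\xi^2-\psi^2\xi)/2$, the element $-\lambda^2t-2t$ equals $t^2/2$. Consider the subring
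\[ R=\Z_{(2)}[[t^2/2]]\oplus t\,\Z_{(2)}[[t^2/2]] . \]
It contains $\Z_{(2)}[[t]]$ and is preserved by $\psi^3$. By Step 1 there is a ring homomorphism
\[ \epsilon\colon R\to\bar K,\qquad t\mapsto t,\quad t^2/2\mapsto d . \]

On $\Z_{(2)}[[t]]$ the map $\epsilon$ commutes with $\psi^2$, by \eqref{eq:psi2}. On all of $R$ it commutes with $\psi^3$. For $t$ this is \eqref{eq:psi3}. For $d$, note that
\[ \psi^3d=-\lambda^2(\psi^3t)-2\psi^3t \]
holds both in $K$ and in $\Q[[t]]$. By \eqref{eq:psi3} and the $\lambda$-ring identities, the right side is the same integral polynomial in $t$ and $d$ in both rings.

Let $\operatorname{val}$ denote the $2$-adic valuation. The classical series for $\arcsin^2$ gives
\[ a:=\theta^2=\sum_{m\ge1}(-1)^{m-1}\frac{2^{m+1}}{m^2\binom{2m}{m}}\,t^m=2t-\tfrac13t^2+\cdots . \]
We have $\operatorname{val}\binom{2m}{m}=m-\operatorname{val}(m!)$. So if $e=\operatorname{val}(m)$, the coefficient of $t^m$ has valuation
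\[ 1+\operatorname{val}(m!)-2e\ \ge\ 2^e-2e\ \ge\ 0 . \]
Hence $a\in2t+t^2\Z_{(2)}[[t]]$, and so $a/2\in R$. Moreover $\psi^3a=9a$.

\emph{Step 3: the class $\psi^2v$.} Put $y=\psi^2v=vx$. In $\bar K$ we have $\psi^2y=y\,\psi^2x=y(2x^2-1)$. The series
\[ y_0=\frac{\sinh2\theta}{2\theta}=\sum_{j\ge0}\frac{4^j}{(2j+1)!}\,a^j \]
lies in $\Z_{(2)}[[t]]$ and satisfies the same equation, $\psi^2y_0=y_0\cosh2\theta$. So $y/\epsilon(y_0)$ is an element of rank $1$ fixed by $\psi^2$.

On the skeletal filtration quotients of the rank zero part of $K$, the operator $\psi^2-1$ acts by the units $2^j-1$ with $j\ge1$. It is therefore surjective on the rank zero part of $\bar K$. That part is a finitely generated $\Z_{(2)}$-module, so $\psi^2-1$ is also injective on it. We conclude that $y=\epsilon(y_0)$ in $\bar K$.

\emph{Step 4: the solution.} Define
\[ F=\sum_{j\ge1}\frac{2\cdot8^j}{(2j+1)!\,(9^j-1)}\,\Bigl(\frac a2\Bigr)^j . \]
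We have $\operatorname{val}((2j+1)!)\le2j-1$ and $\operatorname{val}(9^j-1)=3+\operatorname{val}(j)$. So the $j$-th coefficient has valuation at least $j-1-\operatorname{val}(j)\ge0$, and $F\in R$. By construction, $(\psi^3-1)F=2(y_0-1)$.

Let $\tilde F\in K$ lift $\epsilon(F)$. Then $(\psi^3-1)\tilde F$ and $2(y-1)$ differ by an element killed by $2$. Hence, in $K$,
\[ (\psi^3-1)(2\tilde F)=4(y-1)=2vV-4 . \]
This is \eqref{eq:goal}.
\end{proof}

\subsection{The moduli space}\label{sub:moduli}

An \emph{instanton} is an $SU(2)$-connection $A$ with $F_A^+=0$. On a bundle with $c_2=1$ over a closed manifold, its energy $\int|F_A|^2$ equals $8\pi^2$. We use the following three results.

\begin{enumerate}
\item[(U)] (Uhlenbeck \cite{U1}, \cite[\S\S2.3, 4.4]{DK}.) Let $g_i$ be metrics on a $4$-manifold which converge smoothly on compact sets, and let $A_i$ be $g_i$-instantons. Suppose that the curvatures are uniformly bounded on compact sets, or that the energies tend to $0$. Then, after gauge transformations, a subsequence converges smoothly on compact sets.

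\item[(A)] (Atiyah--Hitchin--Singer \cite{AHS}, \cite[\S3.4]{DK}.) On the round $S^4$, the gauge classes of instantons with $c_2=1$ form an open $5$-ball, and they are all regular. For a point of the ball other than the centre, $|F_A|$ has its unique maximum at the corresponding point of $S^4$. By removal of singularities \cite{U2}, a non-flat instanton on $\R^4=\HH$ of energy at most $8\pi^2$ is, up to gauge, translation and dilation,
\[ I=\frac{\operatorname{Im}(\bar y\,dy)}{1+|y|^2},\qquad |F_I|^2=\frac{48}{(1+|y|^2)^4}. \]
Its energy is exactly $8\pi^2$.

\item[(F)] (Freed--Uhlenbeck \cite[Theorem 3.4]{FU}, \cite[\S4.3]{DK}.) At an irreducible instanton on a closed simply connected $4$-manifold, the map $(A,g)\mapsto F_A^{+_g}$ has surjective derivative.
\end{enumerate}

Choose a fibrewise metric on $E$ which is round over $U$. Let $Z$ be the space of pairs $(b,[A])$, where $[A]$ is a gauge class of instantons with $c_2=1$ on $E_b$. All these connections are irreducible, since $H^2(S^4)=0$. Over $U$ they are regular by (A). By (F) and the Sard--Smale theorem, an arbitrarily small perturbation of the metric away from $U$ makes the parametrised equation transverse everywhere. Then $Z$ is a smooth manifold of dimension $k+5=n+1$. Its charts come from local trivialisations of $E$, and are compatible by elliptic regularity.

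Define the scale $\mu(A)>0$ by $\max|F_A|^2=48\,\mu(A)^{-4}$. By (U), the subset $\{\mu\ge\mu_0\}$ of $Z$ is compact for every $\mu_0>0$. Fix $r_0>0$ such that $3r_0$ is less than the injectivity radius of every fibre.

The next lemma is the usual description of a single bubble. We include the proof because it is needed uniformly in $b$. It replaces the collar theorem of \cite{Do}, which we do not use.

\begin{lemma}\label{lem:bubble}
For each $\delta>0$ there are $L\ge1/\delta$ and $0<\mu_0<r_0/L$ such that the following holds whenever $\mu=\mu(A)<\mu_0$. The function $|F_A|$ has its maximum at a unique point $c=c(A)$. Let $A_r$ denote the pull-back of $A$ to the unit sphere $S(T^v_c)$ under $y\mapsto\exp_c(ry)$. Then:
\begin{enumerate}
\item[(a)] In a radial gauge centred at $c$, and for a suitable isometry $T^v_c\cong\HH$, the connection $A_{L\mu}$ is $\delta$-close in $C^0$ to the flat connection $\bar y\,dy$.
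\item[(b)] For $L\mu\le r\le r_0$, the connection $A_r$ is, in some gauge, $\delta$-close in $C^1$ to the product connection.
\item[(c)] Outside the ball of radius $r_0$ about $c$, we have $|F_A|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any sequence $(b_i,[A_i])$ in $Z$ with $\mu_i=\mu(A_i)\to0$, and let $c_i$ be a maximum point of $|F_{A_i}|$. Pull back by $y\mapsto\exp_{c_i}(\mu_iy)$. The rescaled metrics converge to the flat metric and the rescaled curvatures are bounded. By (U) and (A), a subsequence converges to $I$ on compact sets. The limit accounts for all the energy. Thus
\begin{equation}\label{eq:energy}
\int_{E_{b_i}\smallsetminus B(c_i,L_i\mu_i)}|F_{A_i}|^2\to0\qquad\text{whenever }L_i\to\infty .
\end{equation}

Let $c_i'$ be another maximum point. Its distance from $c_i$ is $O(\mu_i)$, since otherwise there would be two disjoint bubbles and too much energy. The function $|F_I|^2$ has a unique maximum, which is non-degenerate. So $c_i'=c_i$ for large $i$. Statement (c) follows from \eqref{eq:energy} and (U).

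Suppose that (b) fails for every choice of $L$ and $\mu_0$. Then there is a sequence as above with radii $r_i\le r_0$ violating (b), and with $r_i/\mu_i\to\infty$. Rescale the annuli $r_i/2<r<2r_i$ to unit size. A subsequence of the metrics converges, and the energies tend to $0$ by \eqref{eq:energy}. By (U), a subsequence of the connections converges to a flat connection on a simply connected annulus. This is a contradiction. So (b) holds for some $L$ and $\mu_0$, and it persists when $L$ is increased and $\mu_0$ decreased.

Finally, on the sphere of radius $L$, the connection $I$ pulls back to $\frac{L^2}{1+L^2}\,\bar y\,dy$. Convergence on compact sets implies convergence in radial gauge. So (a) holds if we first take $L$ large and then $\mu_0$ small.
\end{proof}

\begin{proposition}\label{prop:moduli}
There are a compact manifold $\M$ of dimension $n+1$ with boundary $N$, a map $\M\to B$, a bundle $\V$ of charge one over $E_\M$, and a map $c\colon N\to E$ over $B$, such that:
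\begin{enumerate}
\item[(i)] there is a non-empty open set $O\subset E$ for which $c^{-1}(O)\to O$ is a diffeomorphism;
\item[(ii)] $\V|_{E_N}$ is concentrated along $c$;
\item[(iii)] in the notation of \eqref{eq:v}, $T\M$ is stably isomorphic to $2v\,V_\R-\ad V$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\delta$ small and apply Lemma~\ref{lem:bubble}. Let $U'$ be a small open disc in the interior of $U$. Over $U'$, the space $Z$ is the product of $U'$ with the open $5$-ball. Choose a smooth proper function $\rho\colon Z\to[0,\infty)$ which over $U'$ depends only on the radius in the ball, and is strictly increasing in it. Let $\rho_0$ be a regular value so large that $\mu<\mu_0$ on $\rho^{-1}(\rho_0)$. Put
\[ \M=\rho^{-1}[0,\rho_0],\qquad N=\rho^{-1}(\rho_0). \]

The unique maximum point $c(A)$ depends continuously on $A$, so it defines a map $c\colon N\to E$. By (A), statement (i) holds with $O=S^4\times U'$. Over $E_\M$ there is a universal $SO(3)$-bundle, with a tautological connection along the fibres \cite[\S5.1]{DK}. By Lemma~\ref{lem:lift} it has the form $\ad\V$.

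\emph{Proof of (ii).} Call a trivialisation over a unit sphere $S(T^v_c)$ \emph{almost parallel} if its connection form tends to zero uniformly with $\delta$. Two almost parallel trivialisations differ by a map with small derivative, and hence with small image.

Suppose that a connection on a quaternionic line bundle over $S^3$ is $C^1$-close, in some gauge, to the product connection. Then the lowest eigenspace $\Pi$ of $\nabla^*\nabla$ is a quaternionic line. Its unit vectors are $C^1$-close to non-zero constant sections. Evaluating and normalising lengths gives an almost parallel trivialisation with fibre $\Pi$. This construction is gauge invariant and continuous in the connection.

Apply it to the connections $A_r$ for $L\mu\le r\le r_0$, using Lemma~\ref{lem:bubble}(b). The lines $\Pi(A_r)$ form a bundle over $N\times[0,1]$. This bundle is isomorphic to the pull-back of its restriction $V''\to N$ to the end $r=L\mu$. We obtain a trivialisation of $\V$ with fibre $V''$ over the region $L\mu\le r\le r_0$. It is almost parallel on each sphere.

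For $z\in E$, consider the complement of the open ball $B(z,r_0)$ in the fibre through $z$. These complements form a smooth bundle over $E$ with compact contractible fibres. Fix a smooth fibrewise contraction onto a section. Parallel transport along its tracks trivialises $\V$ outside $B(c,r_0)$, with connection form bounded by a fixed multiple of the maximum of $|F_A|$ there. By Lemma~\ref{lem:bubble}(c), this trivialisation is almost parallel on the sphere $r=r_0$.

On that sphere the two trivialisations therefore differ by a map with small image. We deform this map to its normalised mean value, which is a constant. The trivialisations then fit together. So $\V$ is trivialised with fibre $V''$ outside $B(c,L\mu)$, almost parallel on the boundary sphere.

Inside this ball use radial parallel transport, with fibre $V'=\V_c$. Let
\[ \gamma\colon S(T^v_c)\to S(\Hom_\HH(V',V'')) \]
be the transition function. By Lemma~\ref{lem:bubble}(a), changing the radial trivialisation by the linear map $y$ makes it almost parallel. Hence $\gamma$ is $C^0$-close to a linear isometry. For small $\delta$ there is a unique linear isometry $\ell$ nearest to $\gamma$ in $L^2$. It depends continuously on the point of $N$, and is also $C^0$-close to $\gamma$. Deforming $\gamma$ to $\ell$ along great circles proves (ii).

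\emph{Proof of (iii).} The bundle $TB$ is stably trivial. By transversality, $T\M$ is therefore stably the index of the family
\[ d_A^*\oplus d_A^+\colon\Omega^1(\ad\V)\to\Omega^0(\ad\V)\oplus\Omega^+(\ad\V). \]
Write $\ind(\xi)\in KO(\M)$ for the index of $d^*\oplus d^+$ twisted by $\xi\in KO(E_\M)$. This is a $KO(\M)$-linear function of $\xi$. Hodge theory on $S^4$ gives $\ind(1)=-1$.

Tensor product over $\HH$ pairs two quaternionic classes to a real one, and $\V\otimes_\HH\V=1+\ad\V$. Since $s\otimes_\HH s=0$, equation \eqref{eq:v} gives
\[ \ad\V=\ad V+2v\,(V\otimes_\HH s). \]

We may represent $s$ by a class supported in a small ball in $\R^4\smallsetminus D^4$, where $E$ is smoothly a product. The operator $d^*\oplus d^+$ has the symbol of the Dirac operator twisted by a half-spinor bundle. Over this ball, that bundle is the product bundle $\HH$. The Dirac operator twisted by $s$ has index $\pm1\in KO(\mathrm{pt})$. So excision and the real index theorem for families \cite{AS} give
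\[ \ind(V\otimes_\HH s)=\pm V\otimes_\HH\HH=\pm V_\R . \]
Thus $\ind(\ad\V)=-\ad V\pm2vV_\R$. The left side has rank $5$, so the sign is $+$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and \ref{thm:stable}}\label{sub:proof}

Let $\M$, $N$, $\V$ and $c$ be as in Proposition~\ref{prop:moduli}. By part (iii) of that proposition, \eqref{eq:ad} and Proposition~\ref{prop:J}, the stable normal bundle of $\M$ has odd order in $J(\M)$. Its spherical fibration is therefore trivial after localisation at $2$.

The Pontrjagin--Thom collapse now gives a class in $\pi^s_{n+1}(\M/N)_{(2)}$ which represents the mod $2$ fundamental class of $(\M,N)$. Its boundary
\[ \zeta\in\pi^s_n(N_+)_{(2)} \]
represents the mod $2$ fundamental class of $N$, and maps to zero in $\pi^s_n(\M_+)_{(2)}$.

The map $\nu(\V)\colon\M\to G_4/O_4$ is defined on all of $\M$. By Proposition~\ref{prop:moduli}(ii) and Lemma~\ref{lem:conc}, its restriction to $N$ is homotopic to $u\circ q\circ c$. Hence
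\[ u_*(q\circ c)_*\zeta=0\quad\text{in }\pi_n^s(G_4/O_4)_{(2)} . \]
By Proposition~\ref{prop:moduli}(i), the map $q\circ c$ has odd degree. So $(q\circ c)_*\zeta$ is a unit in $\pi_n^s(S^n)_{(2)}=\Z_{(2)}$. Therefore the stable class of $u$ vanishes at $2$. This proves Theorem~\ref{thm:stable}.

Since $G/O$ is an infinite loop space \cite{BV}, the homomorphism $\pi_n(G_4/O_4)\to\pi_n(G/O)$ factors through $\pi_n^s(G_4/O_4)$. By Lemma~\ref{lem:normal}, $\Phi(\Sigma_\varphi)$ has odd order. The kernel of $\Phi$ is $bP_{n+1}$, which vanishes for even $n$ \cite{KM}. This proves Theorem~\ref{thm:main}. \qed

\begin{remark}
The prime $2$ enters only through Proposition~\ref{prop:J}. Its proof uses that the numbers $4^j/(2j+1)!$ are $2$-integral, and this has no analogue at odd primes.
\end{remark}

\subsection{Positive scalar curvature: Theorem~\ref{thm:psc}}

A null-homotopy of $T_*\varphi$ gives a fibrewise metric of positive scalar curvature on $E$ which is round over $U$. The small perturbation of Section~\ref{sub:moduli} preserves positivity. We construct $\M$ using this metric.

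The untwisted Dirac operators on the fibres are invertible, by the Lichnerowicz formula. So \eqref{eq:v} shows that the Dirac family twisted by $\V$ has index $\pm v\in KO(\M)$.

On positive spinors twisted by an instanton $A$, the curvature term $F_A^+$ in the Weitzenb\"ock formula vanishes. Hence
\[ D_A^*D_A=\nabla_A^*\nabla_A+\tfrac14\operatorname{scal}>0 . \]
The kernels are therefore zero, and the cokernels form a real line bundle representing $v$. In particular $\psi^2v=1$.

The first relation in \eqref{eq:rel} was derived without localising. It now reads $vV=2$ in $K(\M)$, so $2vV_\R$ is stably trivial. By \eqref{eq:ad} and Proposition~\ref{prop:moduli}(iii), $T\M$ is stably fibre homotopy trivial.

The argument of Section~\ref{sub:proof} then applies integrally, with $q\circ c$ of degree $\pm1$. It shows that $u$ is stably null-homotopic. Hence $\Phi(\Sigma_\varphi)=0$. \qed

\appendix
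\section{The last stage of the filtration: table of values}

The table records what Theorem~\ref{thm:main} gives in dimensions $n\le18$ where $\Phi(\Theta_n)$ has $2$-torsion. In this range, $\coker(J_n)$ has odd torsion only for $n=10$ and $n=13$ \cite{To}. Compare the table in the appendix of \cite{CS}, where the cases $n=8$, $14$ and $16$ are recorded as open.

\medskip
\begin{center}
\begin{tabular}{|c|l|l|}
\hline
$n$ & $\Theta_n/bP_{n+1}$ & Spheres from the $4$-disc\\ \hline
$8$ & $\Z/2$ & $\Gamma^8_4=0$\\ \hline
$9$ & $(\Z/2)^2$ & $\Gamma^9_5\subset bP_{10}$\\ \hline
$10$ & $\Z/6$ & $\Gamma^{10}_6\subset\Z/3$\\ \hline
$14$ & $\Z/2$ & $\Gamma^{14}_{10}=0$\\ \hline
$15$ & $\Z/2$ & $\Gamma^{15}_{11}\subset bP_{16}$\\ \hline
$16$ & $\Z/2$ & $\Gamma^{16}_{12}=0$\\ \hline
$17$ & $(\Z/2)^3$ & $\Gamma^{17}_{13}\subset bP_{18}$\\ \hline
$18$ & $\Z/8\oplus\Z/2$ & $\Gamma^{18}_{14}=0$\\ \hline
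\end{tabular}
\end{center}

\end{document}
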